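\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newtheorem{note}[definition]{Note}
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{proposition}[definition]{Proposition}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\newcommand{\pf}{\noindent {\it Proof:} }
\newcommand{\epf}{\hfill $\Box$ \medskip}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{\bf Infinite $P$- and $Q$-polynomial\\ association schemes and the\\
symmetric spaces of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare two properties of an association scheme on an infinite compact
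space: (i) the $P$-polynomial property, which says that the space is connected
and the relations are indexed by distance; (ii) the $Q$-polynomial property.
We prove that they are equivalent, and that they hold only for the spheres, the
real, complex and quaternionic projective spaces, and the Cayley plane. No group
action or differentiable structure is assumed. This settles the infinite case of
the conjecture and the classification problem of Bannai and Ito, and determines
the infinite Delsarte spaces. As an application, we show that an approximately
distance-regular finite graph of large diameter is either quasirandom or close
to one of these spaces.

\medskip
\noindent
{\bf Keywords}. Association scheme, distance-regular graph, $Q$-polynomial,
Delsarte space, symmetric space.
\hfil\break
\noindent {\bf 2020 Mathematics Subject Classification}.
Primary: 05E30. Secondary: 33C45; 53C35; 54E45.
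\end{abstract}

\section{Introduction}

In \cite{IT} Ito and Terwilliger mapped the $q$-tetrahedron algebra into the
subconstituent algebra of a distance-regular graph of $q$-Racah type. They
pointed out that they knew of no graph besides a cycle that meets their
hypotheses. That work belongs to a program begun by Bannai and Ito in \cite{BI},
which has two goals. The first is to prove that a primitive association scheme
with sufficiently many classes is $P$-polynomial if and only if it is
$Q$-polynomial. The second is to classify the schemes that have both properties.
See \cite[Section 18.1]{DKT} and \cite[Section 1]{GK} for an account.

Both goals were suggested by a theorem of Wang \cite{Wang}: a compact connected
two-point homogeneous metric space is a symmetric space of rank one. However,
Wang's theorem is about a group action, whereas an association scheme records
only the numerical regularity that such an action would produce. The difference
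matters. In \cite{vDK} and \cite{QXGK} there are $P$- and $Q$-polynomial schemes
with arbitrarily many classes that are not even vertex-transitive. In \cite{DR}
there are noncompact manifolds that are distance-regular but not two-point
homogeneous. So Wang's theorem does not answer the questions of Bannai and Ito
even in the setting that suggested them.

In the present paper we answer both questions in that setting. We consider an
association scheme on an infinite compact space $X$ with a probability measure
$\mu$ (formal definitions are in Section 2). Theorem \ref{thm:main} states that
the following are equivalent:
\begin{enumerate}
\item the scheme is $P$-polynomial;
\item the scheme is $Q$-polynomial;
\item the scheme is the distance scheme of a sphere, a projective space over
$\R$, $\C$ or $\mathbb H$, or the Cayley plane.
\end{enumerate}
Thus the group can be removed from Wang's theorem. It is enough that the measure
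of the intersection of two balls depend only on their radii and the distance
between their centers. The theorem also classifies the infinite Delsarte spaces
of Neumaier \cite{Neu}, and it shows that $q$-Racah type has no infinite compact
counterpart. The key step is Theorem \ref{thm:smooth}, which holds for every
compact association scheme: its image in a finite sum of eigenspaces is a smooth
manifold.

We then return to finite graphs. In Theorem \ref{thm:graphs} we show that a graph
of large diameter, whose intersection numbers are approximately constant, is
either quasirandom or close to one of the spaces in item 3. All of these spaces
occur. We do not settle the exact finite conjecture of Bannai and Ito. The
classical families of distance-regular graphs lie on the quasirandom side of our
dichotomy.

The closest earlier results assume some smoothness or curvature bound. In
\cite{Sz} Szab\'o proved the Lichnerowicz conjecture for compact simply connected
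harmonic manifolds, and in \cite{CH} Csik\'os and Horv\'ath characterized
harmonic manifolds by intersections of balls. In \cite{Hu} Huang obtained
smoothness results for harmonic spaces with a synthetic lower bound on the Ricci
curvature. On the algebraic side, Connett and Schwartz \cite{CS} characterized
the Jacobi polynomials by their product formula, and Martin and Williford
\cite{MW} showed that there are only finitely many finite $Q$-polynomial schemes
with a given first multiplicity at least 3. Scaling limits of vertex-transitive
graphs were studied in \cite{BFT}. We borrow several ideas. Lemma \ref{lem:alg}
follows Kirchheim and Preiss \cite{KP}, and the averaging in Lemma
\ref{lem:measure} goes back to Christensen \cite{Ch}. Once smoothness is known,
Lemma \ref{lem:circle} and the later part of Section 5 follow the strategy of
Szab\'o. We include proofs of all these steps.

\medskip
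\noindent
The sections are arranged as follows. Section 2 sets up the basic theory of
compact association schemes. Section 3 describes the symmetric spaces of rank
one. Section 4 constructs the smooth structure. Section 5 treats the
$P$-polynomial property. Section 6 contains the classification, and Section 7
the application to graphs.

\medskip
\noindent
Functions and vector spaces are real unless we say otherwise, and geodesics have
unit speed.

\section{Compact association schemes; preliminaries}

Let $X$ denote a compact metrizable space. Let $\mu$ denote a Borel probability
measure on $X$ that has full support, meaning that it is positive on every
nonempty open set.

\begin{definition}\rm
\label{def:scheme}
A {\it compact association scheme} on $(X,\mu)$ is a continuous map $R$ from
$X\times X$ onto a compact metrizable space $I$, with a distinguished point
$0\in I$, such that:
\begin{enumerate}
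\item $R(x,y)=0$ if and only if $x=y$;
\item $R(x,y)=R(y,x)$ for all $x,y\in X$;
\item for all continuous $f,g:I\to\R$, the integral
\[
\int_X f(R(x,z))\,g(R(z,y))\,d\mu(z)
\]
depends only on $R(x,y)$.
\end{enumerate}
The fibers of $R$ are called the {\it relations}. We identify schemes that have
the same relations. The scheme is {\it infinite} whenever $X$ is infinite.
\end{definition}

\begin{note}\rm
For finite $X$ this is the usual notion of a symmetric association scheme.
Related definitions for infinite spaces appear in \cite{BS,Voit}.
\end{note}

From now until the end of Section 6 we fix a compact association scheme. Let $M$
denote the space of continuous functions on $X\times X$ that are constant on each
relation. These are the functions $f(R(x,y))$ with $f$ continuous on $I$. We call
$M$ the {\it Bose-Mesner algebra}. Each $F\in M$ acts on the {\it standard module}
$V=L^2(X,\mu)$ as a compact self-adjoint integral operator.

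The space $M$ is closed under uniform limits, under the pointwise product
$F\circ G$, and under the operator product $FG$. Since the elements of $M$ are
symmetric, $FG=GF$. Taking $G=1$, we find that $\int F(x,z)\,d\mu(z)$ is
independent of $x$. So the distribution of $R(x,\cdot)$ is independent of $x$.

\begin{lemma}
\label{lem:triangle}
Assume $R(x,y)=R(x',y')$. Then for each $z\in X$ there exists $z'\in X$ such that
$R(x',z')=R(x,z)$ and $R(z',y')=R(z,y)$.
\end{lemma}
\pf
Take $f,g\geq 0$ that are positive at $R(x,z)$, $R(z,y)$ respectively and have
small supports. The integral in Definition \ref{def:scheme} is positive for
$x,y$, and hence for $x',y'$. So its integrand for $x',y'$ is positive at some
point. Shrink the supports and take a limit point.
\epf

\begin{lemma}
\label{lem:idem}
The standard module is an orthogonal sum of finite-dimensional spaces $V_j$ of
continuous functions, with the following properties.
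\begin{enumerate}
\item Each element of $M$ acts on $V_j$ as a scalar, and the kernel $E_j$ of the
orthogonal projection onto $V_j$ lies in $M$.
\item The span of the $E_j$ consists of the elements of $M$ that have finite
rank. It is closed under $\circ$.
\item The span of the $E_j$ is uniformly dense in $M$. In particular the $E_j$
distinguish the relations.
\end{enumerate}
\end{lemma}
\pf
Choose nonnegative $G_n\in M$ with row integrals 1, whose supports shrink to the
diagonal. Then $G_nv\to v$ uniformly for continuous $v$, and in norm for all
$v\in V$. So no nonzero vector is annihilated by $M$. By the spectral theorem,
$V$ is the orthogonal sum of the maximal common eigenspaces $V_j$ of $M$. These
have finite dimension and consist of continuous functions.

Fix $j$, and pick $F\in M$ that acts on $V_j$ as the identity. There are
polynomials $p_n$ such that $p_n(F)$ tends in operator norm to the projection $E$
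onto the 1-eigenspace of $F$. The kernels $Fp_n(F)F$ lie in $M$ and converge
uniformly, so $E\in M$. The range of $E$ is a sum of finitely many $V_i$, and $M$
distinguishes these. Therefore $E_j\in M$.

This proves the first assertion. The second follows, since a pointwise product
of kernels of finite rank has finite rank. For the third, let $F\in M$. Then
$G_nFG_n\to F$ uniformly, and for each $n$ the series $\sum_j G_nFE_jG_n$
converges uniformly to $G_nFG_n$.
\epf

We call the $E_j$ the {\it primitive idempotents}. Observe that
$E_j(x,x)=m_j$ for all $x$, where $m_j=\dim V_j$.

\begin{definition}\rm
\label{def:rep}
Let $J$ denote a nonempty finite set of indices. Put $E_J=\sum_{j\in J}E_j$ and
$V_J=\sum_{j\in J}V_j$. For $x\in X$ define $\hat x=E_J(x,\cdot)\in V_J$, so that
\[
\langle \hat x,\hat y\rangle=E_J(x,y)\qquad\qquad (x,y\in X).
\]
We call $J$ {\it faithful} whenever $x\mapsto\hat x$ is injective.
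\end{definition}

\begin{lemma}
\label{lem:poly}
For $s\geq0$ let $\mathcal P_s$ denote the space of functions on $X$ that are
polynomials in $\hat x$ of degree at most $s$. Then $\mathcal P_s$ is a sum of
finitely many $V_j$. If $J$ is faithful, then each $V_j$ is contained in some
$\mathcal P_s$.
\end{lemma}
\pf
The homogeneous polynomials of degree $s$ form the range of the $s$th pointwise
power of $E_J$. This power is an element of $M$ with finite rank, so its range is
a sum of finitely many $V_j$. If $J$ is faithful, then $\bigcup_s\mathcal P_s$ is
dense in $V$ by the Stone-Weierstrass theorem.
\epf

\begin{definition}\rm
\label{def:PQ}
Assume the scheme is infinite.
\begin{enumerate}
\item It is {\it $P$-polynomial} whenever $X$ is connected and $I$ can be taken to
be a real interval $[0,\ell]$.
\item It is {\it $Q$-polynomial} whenever the primitive idempotents have an
ordering $E_0,E_1,\ldots$ such that $E_j$ is a polynomial of degree $j$ in $E_1$,
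with respect to $\circ$, for all $j\geq 0$.
\item It is {\it primitive} whenever the only closed equivalence relations on $X$
that are unions of relations are the diagonal and $X\times X$.
\end{enumerate}
\end{definition}

\begin{note}\rm
A finite scheme is $P$-polynomial when $R$ is the distance function of a
connected graph. The direct analogue would require $R$ to be a geodesic metric.
Our definition asks for less. It does not even require the triangle inequality.
\end{note}

\section{The symmetric spaces of rank one}

By Cartan's classification, the compact connected Riemannian symmetric spaces of
rank one are, up to scale,
\begin{equation}
\label{eq:list}
S^n\ \ (n\geq1),\qquad
\R P^n,\ \C P^n,\ \mathbb HP^n\ \ (n\geq2),\qquad \mathbb OP^2 .
\end{equation}
See \cite{Hel}. We call these the {\it rank one spaces}.

\begin{example}\rm
\label{ex:cross}
Let $S$ denote a rank one space, with distance function $d$, diameter $\ell$, and
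normalized volume $\mu$. The isometry group is transitive on the pairs at any
given distance, so $R=d$ is a compact association scheme. We call it the {\it
distance scheme} of $S$. It is $P$-polynomial. Its primitive idempotents are
Jacobi polynomials in $\cos(\pi d/\ell)$, one of each degree \cite{Gan}, so it is
also $Q$-polynomial.
\end{example}

We will recognize these spaces by their geodesics.

\begin{lemma}
\label{lem:circle}
Let $S$ denote a compact connected submanifold of a Euclidean space, with
$\dim S\geq 1$. Assume there exists $\omega>0$ such that every geodesic $\gamma$
of $S$ satisfies $\gamma'''=-\omega^2\gamma'$. Then $S$ is a rank one space.
\end{lemma}
\pf
Let $\gamma$ denote a geodesic starting at $x$. Then
\[
\gamma(t)=x+\frac{\sin\omega t}{\omega}\,\gamma'(0)
+\frac{1-\cos\omega t}{\omega^2}\,\gamma''(0).
\]
Here $\gamma'(0)$ is tangent to $S$ at $x$, and $\gamma''(0)$ is normal. So the
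Euclidean reflection in the affine normal space at $x$ sends $\gamma(t)$ to
$\gamma(-t)$. Every point of $S$ lies on a geodesic through $x$, so this
reflection preserves $S$. Therefore $S$ is a symmetric space. All its geodesics
are closed, so it has no totally geodesic flat torus of dimension at least 2.
Hence its rank is one.
\epf

\section{The smooth structure}

In this section we make no polynomial assumption. Fix $J$ as in Definition
\ref{def:rep}. Let $Y=\{\hat x\mid x\in X\}$, and let $\bar\mu$ denote the image
of $\mu$ on $Y$. The measure $\bar\mu$ has full support. The set $Y$ lies on the
sphere $\|z\|^2=m$, where $m=\dim V_J$, and the distribution of
$\langle y,\cdot\rangle$ under $\bar\mu$ is the same for all $y\in Y$.

For $y\in Y$ and $r>0$ put $B_r(y)=\{z\in Y\mid \|z-y\|<r\}$. The number
$b(r)=\bar\mu(B_r(y))$ is positive and independent of $y$. Let $A_r$ denote the
operator that averages a function over these balls. As an operator on $V$, its
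kernel is a bounded pointwise limit of elements of $M$. Therefore
\begin{equation}
\label{eq:Ar}
A_r\ \mbox{acts on each $V_j$ as a scalar.}
\end{equation}

\begin{theorem}
\label{thm:smooth}
The set $Y$ is a compact smooth submanifold of $V_J$, whose components all have
the same dimension. The measure $\bar\mu$ is its normalized Riemannian volume.
The Laplacian $\Delta$ of $Y$ acts as a scalar on each $V_j$ that is contained in
some $\mathcal P_s$.
\end{theorem}

\noindent Three lemmas prepare for the proof.

\begin{lemma}
\label{lem:alg}
The set $Y$ is a real algebraic subset of $V_J$.
\end{lemma}
\pf
For $s\geq0$, the polynomial $z\mapsto\int\langle z,y\rangle^s\,d\bar\mu(y)$ takes
a constant value $\kappa_s$ on $Y$. Conversely, suppose that $\|z\|^2=m$ and that
these polynomials take the values $\kappa_s$ at $z$. A compactly supported
distribution is determined by its moments. So $\langle z,\cdot\rangle$ has the
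same distribution as $\langle y,\cdot\rangle$ for $y\in Y$, and the support of
this distribution contains $m$. Hence $\langle z,y\rangle=m$ for some $y\in Y$,
and this forces $z=y$.
\epf

Let $Y^\circ$ denote the set of points near which $Y$ is a smooth submanifold. A
real algebraic set is a finite disjoint union of smooth submanifolds, called
strata, such that the closure of a stratum is the union of that stratum and some
strata of smaller dimension \cite[Section 9.1]{BCR}. Call a stratum {\it maximal}
whenever it is not in the closure of another one. The maximal strata of $Y$ are
open in $Y$, and so they lie in $Y^\circ$. Their union is dense in $Y$.

\begin{lemma}
\label{lem:measure}
The manifold $Y^\circ$ has the same dimension $n$ at all its points, and on
$Y^\circ$ the measure $\bar\mu$ is a constant multiple of the volume. The set
$Y\setminus Y^\circ$ is contained in finitely many submanifolds of dimension less
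than $n$.
\end{lemma}
\pf
Let $U\subseteq Y^\circ$ be a connected open set, and let $n$ be its dimension.
Let $g\geq0$ be a nonzero continuous function with compact support in $U$.
Integrate $g(y)$ over the pairs $(y,z)$ with $\|y-z\|<r$, using $\bar\mu$ for $y$
and the volume for $z$. The two orders of integration give
\[
\omega_nr^n\Bigl(\int g\,d\bar\mu+o(1)\Bigr)
=b(r)\Bigl(\int g\,d\!\vol+o(1)\Bigr)\qquad (r\to0),
\]
where $\omega_n$ is the volume of the unit $n$-ball. So $b(r)/(\omega_nr^n)$ has a
finite positive limit $c$, and $\bar\mu=c\vol$ on $U$. Both $n$ and $c$ are
determined by the function $b$, so they do not depend on $U$. In particular every
maximal stratum has dimension $n$, and every other stratum has smaller dimension.
\epf

\begin{lemma}
\label{lem:proj}
There is a polynomial map $P:V_J\to\operatorname{End}(V_J)$ such that, for
$y\in Y^\circ$, $P(y)$ is the orthogonal projection onto the tangent space
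$T_yY$. For every $y\in Y$ the rank of $P(y)$ is $n$.
\end{lemma}
\pf
For $y\in Y$ define
\[
P_r(y)=\frac{n+2}{r^2\,b(r)}\int_{B_r(y)}(z-y)(z-y)^t\,d\bar\mu(z).
\]
By Lemma \ref{lem:measure}, at each $y\in Y^\circ$ this tends to the projection
onto $T_yY$ as $r\to0$. By (\ref{eq:Ar}) and Lemma \ref{lem:poly}, the operator
$A_r$ preserves $\mathcal P_1$ and $\mathcal P_2$. Expanding the integrand, we see
that each entry of $P_r$ lies in $\mathcal P_2$.

The space $\mathcal P_2$ has finite dimension and $Y^\circ$ is dense. So $P_r$
converges uniformly on $Y$, and the entries of its limit lie in $\mathcal P_2$.
Extend these entries to polynomials on $V_J$. By continuity, $P(y)$ is a
projection of rank $n$ for all $y\in Y$.
\epf

\noindent {\it Proof of Theorem \ref{thm:smooth}:}
For $v\in V_J$ consider the polynomial vector field $\xi_v(z)=P(z)v$. Let
$g_1,\ldots,g_k$ generate the ideal of polynomials that vanish on $Y$. The
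derivative $\xi_vg_i$ vanishes on $Y^\circ$, because $\xi_v$ is tangent to $Y$
there. So it vanishes on $Y$, and $\xi_vg_i=\sum_ha_{ih}g_h$ for some polynomials
$a_{ih}$. Along an integral curve of $\xi_v$, the $g_i$ therefore satisfy a
homogeneous linear differential system. By Lemma \ref{lem:alg}, an integral curve
that meets $Y$ stays in $Y$. The flow of $\xi_v$ thus consists of local
diffeomorphisms of $V_J$ that preserve $Y$, and consequently preserve
$Y\setminus Y^\circ$.

Suppose there exists $y\in Y\setminus Y^\circ$. By Lemma \ref{lem:proj} we can
choose $v_1,\ldots,v_n$ such that the vectors $\xi_{v_i}(y)$ are linearly
independent. Applying the $n$ flows to $y$ in succession, for small times, we get
an $n$-dimensional submanifold contained in $Y\setminus Y^\circ$. This
contradicts Lemma \ref{lem:measure}. So $Y=Y^\circ$, and $\bar\mu$ is the
normalized volume.

Finally let $g$ be a smooth function on $Y$. The ball $B_r(y)$ differs from the
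geodesic ball of radius $r$ by a set of relative volume $O(r^2)$. A Taylor
expansion in normal coordinates gives
\[
\Delta g=\lim_{r\to0}\frac{2(n+2)}{r^2}\,(A_rg-g).
\]
The last assertion now follows from (\ref{eq:Ar}).
\epf

\begin{lemma}
\label{lem:dist}
Assume $J$ is faithful, and identify $X$ with $Y$. Then the Riemannian distance
between $x$ and $y$, taken to be infinite for points in different components,
depends only on $R(x,y)$.
\end{lemma}
\pf
Let $d_\varepsilon(x,y)$ denote the infimum of $\sum_i\|\hat x_i-\hat x_{i-1}\|$
over the chains $x=x_0,x_1,\ldots,x_k=y$ whose steps are shorter than
$\varepsilon$. The Riemannian distance is $\lim_{\varepsilon\to0}d_\varepsilon$.
Assume $R(x,y)=R(x',y')$. By repeated use of Lemma \ref{lem:triangle}, any chain
from $x$ to $y$ can be copied to a chain from $x'$ to $y'$ with the same relations
between consecutive terms. So $d_\varepsilon(x,y)=d_\varepsilon(x',y')$.
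\epf

\begin{corollary}
\label{cor:prim}
If the scheme is infinite and primitive, then $X$ is a connected smooth manifold.
\end{corollary}
\pf
Take $J=\{j\}$ with $E_j$ not constant. By primitivity $J$ is faithful. By Theorem
\ref{thm:smooth}, $X$ is a manifold, and its dimension is positive since $X$ is
infinite. By Lemma \ref{lem:dist}, lying in the same component is an equivalence
relation that is a union of relations. It is closed and is not the diagonal, so
$X$ is connected.
\epf

\section{The $P$-polynomial property}

Our goal in this section is to show that the $P$-polynomial property implies the
$Q$-polynomial property.

\begin{assumption}\rm
\label{as:P}
The scheme is infinite, $X$ is connected, and $I=[0,\ell]$.
\end{assumption}

\begin{lemma}
\label{lem:faithful}
Under Assumption \ref{as:P} there exists a faithful $J$.
\end{lemma}
\pf
Pick $j$ with $E_j$ not constant. Let $Z$ denote the closed set of $t\in I$ such
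that $E_j=m_j$ on the relation $R=t$. We claim that $0$ is isolated in $Z$.

Use the map $x\mapsto\hat x$ for $\{j\}$. Then $\hat x=\hat y$ if and only if
$R(x,y)\in Z$. Let $F$ denote a fiber of this map, which is a nonempty proper
closed subset of $X$. Let $W$ denote a component of $X\setminus F$. By the
boundary bumping theorem for continua \cite[Chapter 5]{Nad}, the closure of $W$
contains a point $x\in F$. The values of $R(x,\cdot)$ on $W$ form an interval of
positive numbers with infimum $0$. None of these values is in $Z$, since $W$
misses $F$. If $0$ were not isolated in $Z$, such an interval would meet $Z$. This
proves the claim.

So $Z\setminus\{0\}$ is compact. By Lemma \ref{lem:idem}, for each of its points
$t$ there exists $i$ such that $E_i\neq m_i$ on the relation $R=t$, and hence on
all nearby relations. Finitely many such $i$, together with $j$, form a faithful
set.
\epf

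Fix a faithful $J$. By Theorem \ref{thm:smooth}, $X$ is a compact connected
Riemannian manifold, embedded isometrically in $V_J$. By Lemma \ref{lem:poly},
every $V_j$ consists of smooth functions, and $\Delta$ acts on it as a scalar
$-\lambda_j$. Let $d$ denote the Riemannian distance.

By Lemma \ref{lem:dist} we have $d=\psi(R)$ for a continuous function $\psi$.
This function is strictly increasing. Indeed, if $t_1<t_2=R(x,y)$, then a shortest
path from $x$ to $y$ contains a point $z\neq y$ with $R(x,z)=t_1$, and
$d(x,z)<d(x,y)$. So we may take $R=d$. We scale the embedding so that the diameter
is $\pi$.

\begin{lemma}
\label{lem:min}
Under Assumption \ref{as:P}, every geodesic segment of length at most $\pi$ is a
shortest path.
\end{lemma}
\pf
Let $\gamma$ be a geodesic, and pick $t>0$ so small that $\gamma$ is a shortest
path on $[0,t]$. Some shortest path has length $\pi$. Comparing with it and using
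Lemma \ref{lem:triangle}, we find $z$ with $d(\gamma(0),z)=\pi$ and
$d(\gamma(t),z)=\pi-t$. Follow $\gamma$ up to time $t$, and then take a shortest
path to $z$. The result is a shortest path of length $\pi$. It is a geodesic, so
it coincides with $\gamma$ on $[0,\pi]$.
\epf

Write $E_j(x,y)=m_jf_j(d(x,y))$, and let $\mathcal A$ denote the span of the
functions $f_j$. By Lemma \ref{lem:idem}, $\mathcal A$ is a dense subalgebra of
$C[0,\pi]$.

Fix a geodesic $\gamma$. Let $\Theta(t)$ denote the volume density along $\gamma$
in geodesic polar coordinates about $\gamma(0)$. By Lemma \ref{lem:min}, these
coordinates are valid for $0<t<\pi$. Put $h=\Theta'/\Theta$ and
$\mathcal Lf=f''+hf'$. The formula for the Laplacian of a radial function gives
\begin{equation}
\label{eq:ode}
\mathcal Lf_j=-\lambda_jf_j\qquad\mbox{on }(0,\pi).
\end{equation}
So $\mathcal L\mathcal A\subseteq\mathcal A$. Consequently
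\begin{equation}
\label{eq:square}
(f')^2=\tfrac12\mathcal L(f^2)-f\mathcal Lf\in\mathcal A\qquad\qquad (f\in\mathcal A).
\end{equation}

\begin{lemma}
\label{lem:trig}
Under Assumption \ref{as:P} the following hold.
\begin{enumerate}
\item Each element of $\mathcal A$ is a polynomial in $\cos t$.
\item The function $\Theta^2$ is a trigonometric polynomial.
\end{enumerate}
\end{lemma}
\pf
Consider the smooth curve $c(t)=E_j(\gamma(t),\cdot)$ in $V_j$. By Lemma
\ref{lem:min},
\[
\langle c(s),c(t)\rangle=m_jf_j(|s-t|)\qquad\qquad(|s-t|\leq\pi).
\]
So the Gram matrix of $c(s),c'(s),\ldots,c^{(m_j)}(s)$ depends on neither $s$ nor
$\gamma$. These $m_j+1$ vectors are linearly dependent. A null vector of the Gram
matrix gives a linear differential equation for $c$ with constant coefficients,
and this equation is the same for all geodesics.

Therefore $f_j$ extends to an even entire function, with
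$\langle c(0),c(t)\rangle=m_jf_j(t)$ for all real $t$. From now on we view
$\mathcal A$ as an algebra of entire functions. Putting
$\delta(t)=d(\gamma(0),\gamma(t))$, we have
\begin{equation}
\label{eq:delta}
f(\delta(t))=f(t)\qquad\qquad(f\in\mathcal A,\ t\in\R).
\end{equation}

Take a nonconstant $f\in\mathcal A$. By (\ref{eq:square}) and (\ref{eq:delta}),
also $f'(\delta(t))^2=f'(t)^2$. On a short interval $(\pi,\pi+\varepsilon)$ we have
$f'(t)\neq0$, and so $f'(\delta(t))\neq0$. By (\ref{eq:delta}) and the inverse
function theorem, the continuous function $\delta$ is smooth on this interval,
with $\delta'=\pm1$. Since $\delta\leq\pi=\delta(\pi)$, we get
$\delta(t)=2\pi-t$ there. By analytic continuation $f(2\pi-t)=f(t)$ for all $t$.
So every element of $\mathcal A$ has period $2\pi$.

Since $\mathcal A$ separates the points of $[0,\pi]$, (\ref{eq:delta}) gives
$\delta(2\pi)=0$. This holds for every geodesic and every starting point, so all
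geodesics have period $2\pi$. In view of its differential equation, $c$ is a
trigonometric polynomial, whose degree is bounded in terms of $j$ alone. As $f_j$
is even, the first assertion follows.

We have also shown that the geodesics of $X$, viewed as curves in $V_J$, are
trigonometric polynomials of bounded degree. Differentiating a family of
geodesics, we see that the same is true of the Jacobi fields along $\gamma$ that
vanish at $0$ and are normal to $\gamma$. The function $\Theta^2$ is the Gram
determinant of $\dim X-1$ such fields. This proves the second assertion.
\epf

By Lemma \ref{lem:trig}, $h=(\Theta^2)'/(2\Theta^2)$ extends to a meromorphic
function on $\C$ with period $2\pi$. Its poles are simple and have positive
residues, and it has finite limits as $\operatorname{Im}t\to\pm\infty$. Equation
(\ref{eq:ode}) holds throughout $\C$, and it shows that $h$ is odd.

\begin{lemma}
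\label{lem:poles}
Under Assumption \ref{as:P}, every pole of $h$ lies in $\pi\Z$.
\end{lemma}
\pf
Let $t_0$ be a pole, with residue $\rho>0$. Suppose a holomorphic function $g$ has
a zero of order $e\geq1$ at $t_0$. Then $\mathcal Lg$ has order exactly $e-2$,
since $e(e-1+\rho)\neq0$. The complexification of $\mathcal A$ is invariant under
$\mathcal L$ and consists of entire functions. So none of its elements has odd
order at $t_0$, for otherwise repeated use of $\mathcal L$ would produce a pole.

Let $f=f_j$ be nonconstant. Then $\lambda_j\neq0$, since $X$ is connected.
Comparing orders in (\ref{eq:ode}), we find that $f(t_0)\neq0$, and then that
$f-f(t_0)$ has order 2. So $f-f(t_0)=w^2$ for a local coordinate $w$ at $t_0$.

Every $g\in\mathcal A$ is an even function of $w$. Otherwise we could subtract a
polynomial in $f$ from $g$ and obtain an element of odd order. Thus the local
involution $\sigma:w\mapsto-w$ preserves every element of $\mathcal A$. In
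particular it preserves $f$ and, by (\ref{eq:square}), $(f')^2$. Hence
$(\sigma')^2=1$, and so $\sigma(t)=2t_0-t$.

The elements of $\mathcal A$ are even, so they all have period $2t_0$. A
nonconstant trigonometric polynomial has only real periods, so $t_0$ is real.
Since $\mathcal A$ consists of polynomials in $\cos t$ and separates the points of
$[0,\pi]$, we must have $\cos 2t_0=1$.
\epf

\begin{proposition}
\label{prop:PQ}
Under Assumption \ref{as:P} the scheme is $Q$-polynomial.
\end{proposition}
\pf
Let $\rho_0,\rho_1\geq0$ denote the residues of $h$ at $0,\pi$. Then
\[
h(t)=\frac{\rho_0}{2}\cot\frac t2-\frac{\rho_1}{2}\tan\frac t2,
\]
because by Lemma \ref{lem:poles} the difference of the two sides is entire,
bounded and odd. So $\mathcal L$ is the Jacobi operator with parameters
$\alpha=(\rho_0-1)/2$ and $\beta=(\rho_1-1)/2$. Among the polynomials in $\cos t$,
its eigenfunctions are the multiples of the Jacobi polynomials
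$P_i^{(\alpha,\beta)}(\cos t)$. These have the distinct eigenvalues
$-i(i+\alpha+\beta+1)$, and are orthogonal with respect to $\Theta(t)\,dt$ on
$[0,\pi]$.

By (\ref{eq:ode}) and Lemma \ref{lem:trig}, each $f_j$ is a multiple of one of
these polynomials. The $f_j$ are linearly independent and span a dense subspace of
$C[0,\pi]$, so each degree occurs exactly once. Ordering the $E_j$ by degree gives
the result.
\epf

\section{The classification}

We now turn to the $Q$-polynomial property.

\begin{proposition}
\label{prop:Q}
An infinite $Q$-polynomial scheme is the distance scheme of a rank one space.
\end{proposition}
\pf
Put $K=E_1/m_1$. Every $E_j$ is a polynomial in $K$, so $K$ distinguishes the
relations. In particular $K(x,y)=1$ only for $x=y$, and $J=\{1\}$ is faithful. We
scale the vectors $\hat x$ to have length 1, so that
$\langle\hat x,\hat y\rangle=K(x,y)$. By Theorem \ref{thm:smooth}, $X$ is a compact
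submanifold of $V_1$ with normalized volume $\mu$. Its dimension is positive,
because $X$ is infinite.

For $a\in X$ write $K_a=K(a,\cdot)$. By Theorem \ref{thm:smooth} we have
$\Delta K_a=-\lambda K_a$, with $\lambda$ independent of $a$. The function $K_a$ is
not constant on the component of $a$, so $\lambda>0$. Hence $K_a$ has mean zero on
every component of $X$.

The kernel $K\circ K$ is a linear combination of $E_0,E_1,E_2$, and $\Delta$ acts
as a scalar on each of $V_0,V_1,V_2$. Therefore
\begin{equation}
\label{eq:grad}
\|\nabla K_a\|^2=\tfrac12\Delta(K_a^2)-K_a\Delta K_a=G(K_a),
\end{equation}
where $G$ is a polynomial of degree at most 2 that does not depend on $a$.

Let $\kappa$ denote the minimum of $K_a$ on the component of $a$. Then $\kappa<0$,
since the mean is zero. By (\ref{eq:grad}), $G$ vanishes at $1$ and $\kappa$, is
nonnegative between them, and is not identically zero. So
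\[
G(u)=\omega^2(1-u)(u-\kappa)
\]
for some $\omega>0$, and $\kappa$ does not depend on $a$. On any other component,
the maximum and the minimum of $K_a$ would be zeros of $G$ different from $1$. Then
$K_a$ would equal $\kappa$ on that component, contradicting the fact that its mean
is zero. So $X$ is connected.

Define $\rho:X\to[0,\pi/\omega]$ by
\[
K_a=\frac{1+\kappa}{2}+\frac{1-\kappa}{2}\cos\omega\rho .
\]
On the open set $U$ where $\kappa<K_a<1$, the function $\rho$ is smooth, and
$\|\nabla\rho\|=1$ by (\ref{eq:grad}). Let $x\in U$. The integral curve of
$-\nabla\rho$ from $x$ tends to $a$ at time $\rho(x)$, so $d(a,x)\leq\rho(x)$. Any
path from $a$ to $x$ contains an open arc in $U$ along which $\rho$ goes from $0$
to $\rho(x)$, so $d(a,x)\geq\rho(x)$. Thus $\rho=d(a,\cdot)$ on $U$.

Since $a$ is arbitrary, every geodesic $\gamma$ satisfies
\begin{equation}
\label{eq:gram}
\langle\gamma(s),\gamma(t)\rangle
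=\frac{1+\kappa}{2}+\frac{1-\kappa}{2}\cos\omega(s-t)
\end{equation}
when $|s-t|$ is small. Apply $\partial^3+\omega^2\partial$ in each variable, and
put $s=t$. This gives $\|\gamma'''+\omega^2\gamma'\|^2=0$. By Lemma
\ref{lem:circle}, $X$ is a rank one space.

The geodesics are circles of length $2\pi/\omega$. So the diameter is at most
$\pi/\omega$, and (\ref{eq:gram}) holds for all $s,t$. Hence $K$ is a strictly
decreasing function of the Riemannian distance, and the relations are the distance
relations.
\epf

We can now state the classification.

\begin{theorem}
\label{thm:main}
For an infinite compact association scheme the following are equivalent:
\begin{enumerate}
\item it is $P$-polynomial;
\item it is $Q$-polynomial;
\item there is a homeomorphism from $X$ onto one of the spaces
{\rm(\ref{eq:list})} that carries $\mu$ to the normalized volume and the relations
to the distance relations.
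\end{enumerate}
\end{theorem}
\pf
The first condition implies the second by Proposition \ref{prop:PQ}. The second
implies the third by Proposition \ref{prop:Q}. The third implies the first by
Example \ref{ex:cross}.
\epf

Call a compact metric space $(X,d)$ {\it distance-regular} whenever it carries a
Borel probability measure $\mu$ of full support such that the measure of
\[
\{z\in X\mid d(x,z)\leq r,\ d(y,z)\leq s\}
\]
depends only on $r$, $s$ and $d(x,y)$.

\begin{corollary}
\label{cor:wang}
Let $(X,d)$ be an infinite compact distance-regular metric space that is connected
or primitive. Then $X$ is a rank one space, $\mu$ is its normalized volume, and $d$
is a strictly increasing function of the Riemannian distance. If $d$ is a geodesic
metric, then it is a constant multiple of the Riemannian distance.
\end{corollary}
\pf
The joint distribution of $d(x,\cdot)$ and $d(y,\cdot)$ depends only on $d(x,y)$.
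So $R=d$ is a compact association scheme, and it is this scheme that we call
primitive. By Corollary \ref{cor:prim}, $X$ is connected in either case, so the
scheme is $P$-polynomial. By Theorem \ref{thm:main} we have $d=\chi(d_0)$, where
$d_0$ is the distance on a rank one space and $\chi$ is continuous and injective.
As $\chi(0)=0$, the function $\chi$ is increasing.

Suppose $d$ is geodesic. Apply the triangle inequality for each of $d,d_0$ along a
geodesic of the other. This shows that both $\chi$ and $\chi^{-1}$ are subadditive
near $0$. So $\chi$ is additive, and hence linear, near $0$. Two geodesic metrics
that are proportional at small distances are proportional.
\epf

Following \cite{Neu}, a {\it Delsarte space} is a compact metric space $(X,d)$ with
a Borel probability measure $\mu$ of full support such that, for all $i,j\geq0$,
\[
\int_Xd(x,z)^{2i}\,d(z,y)^{2j}\,d\mu(z)
\]
is a polynomial in $d(x,y)^2$ of degree at most $\min(i,j)$.

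\begin{corollary}
\label{cor:delsarte}
Every infinite Delsarte space is a rank one space, with its normalized volume and
with $d$ proportional to $\sin(\pi d_0/2\ell)$. Here $d_0$ is the Riemannian
distance and $\ell$ is the Riemannian diameter.
\end{corollary}
\pf
By the Weierstrass theorem, $R=d$ is a compact association scheme. Let $M_s$ denote
the space of polynomials in $d^2$ of degree at most $s$. Since $X$ is infinite and
compact, $d$ takes infinitely many values, so $\dim M_s=s+1$. By the hypothesis and
continuity, $MM_s\subseteq M_s$.

If $F\in M_s$ and $FE_j\neq0$, then $E_j\in M_s$. So $M_s$ is spanned by $s+1$
primitive idempotents. The union of the $M_s$ is dense in $M$, and therefore
contains every primitive idempotent. Hence the scheme is $Q$-polynomial, and $d^2$
is an affine function of $E_1$. Now use Proposition \ref{prop:Q} and
(\ref{eq:gram}).
\epf

\begin{remark}\rm
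By Theorem \ref{thm:main} and Example \ref{ex:cross}, the orthogonal polynomials
of an infinite $Q$-polynomial scheme are Jacobi polynomials. So the deformation
parameter that defines $q$-Racah type in \cite{IT} does not occur for infinite
compact schemes.
\end{remark}

\section{Approximately distance-regular graphs}

Let $\Gamma$ denote a finite connected graph with vertex set $X$, path-length
distance $\partial$, and diameter $D\geq1$. Put $d=\partial/D$, and let $\mu$
denote the uniform probability measure on $X$. For $x,y\in X$ let $\pi_{xy}$ denote
the distribution of $(d(x,z),d(y,z))$ in $[0,1]^2$ when $z$ is uniformly random.
Let $\nu_x$ denote the distribution of $d(x,z)$. The masses of $\pi_{xy}$ are the
intersection numbers of the pair $x,y$, divided by $|X|$.

We compare probability measures by the Kantorovich distance $W$. This is the
supremum of the difference between the integrals of a 1-Lipschitz function.

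\begin{definition}\rm
Let $\delta,\varepsilon\geq0$.
\begin{enumerate}
\item $\Gamma$ is {\it $\delta$-distance-regular} whenever
$W(\pi_{xy},\pi_{x'y'})\leq\delta$ for all pairs such that
$\partial(x,y)=\partial(x',y')$.
\item $\Gamma$ is {\it $\varepsilon$-quasirandom} whenever the average of
$W(\pi_{xy},\nu_x\otimes\nu_y)$ over $x,y\in X$ is at most $\varepsilon$.
\item $\Gamma$ is {\it $\varepsilon$-close} to a rank one space $S$ of diameter 1
whenever there is a map $X\to S$ that changes distances by at most $\varepsilon$,
has $\varepsilon$-dense image, and sends $\mu$ to within $\varepsilon$ of the
normalized volume.
\end{enumerate}
\end{definition}

The $0$-distance-regular graphs are the distance-regular graphs. A graph is
quasirandom when, for most pairs $x,y$, the distances from $x$ and $y$ to a random
vertex are nearly independent.

\begin{theorem}
\label{thm:graphs}
For each $\varepsilon>0$ there exists $\delta>0$ with the following property. Every
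$\delta$-distance-regular graph of diameter at least $1/\delta$ is either
$\varepsilon$-quasirandom or $\varepsilon$-close to a rank one space.
\end{theorem}
\pf
Suppose not. Then there are $\delta_n$-distance-regular graphs $\Gamma_n$, with
$\delta_n\to0$ and diameters $D_n\to\infty$, for which both alternatives fail. We
pass to subsequences freely. Each $o(1)$ below is uniform in the vertices.

\medskip
\noindent {\it Step 1: the limiting intersection numbers.}
Observe that $W(\pi_{xy},\pi_{xy'})\leq d(y,y')$. Fix $x$ at one end of a geodesic
of length $D_n$, and let $y$ run along it. By the Arzel\`a-Ascoli theorem, we may
assume that there is a continuous family $\{\pi_t\}_{0\leq t\leq1}$ of probability
measures on $[0,1]^2$ such that
\[
W(\pi_{xy},\pi_{d(x,y)})=o(1)\qquad\mbox{for all vertices $x,y$ of $\Gamma_n$.}
\]
Each $\pi_t$ is invariant under the exchange of coordinates, and $\pi_0$ is
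supported on the diagonal. The first marginal of $\pi_{xy}$ equals that of
$\pi_{xx}$. So all marginals of all the $\pi_t$ equal one measure $\nu$, and
$W(\nu_x,\nu)=o(1)$.

For $f,g\in C[0,1]$ put $(f*g)(t)=\int f\otimes g\,d\pi_t$. On $\Gamma_n$, the
operator product of the kernels $f(d)$ and $g(d)$ equals $(f*g)(d)+o(1)$. Taking
row averages gives $\int f*g\,d\nu=\int f\,d\nu\int g\,d\nu$.

No $\Gamma_n$ is $\varepsilon$-quasirandom, so
$\int W(\pi_t,\nu\otimes\nu)\,d\nu(t)\geq\varepsilon$. Hence
$\pi_t\neq\nu\otimes\nu$ for some $t$ in the support of $\nu$. By symmetry and
polarization, there exists $g\in C[0,1]$ such that $\int g\,d\nu=0$ and
$(g*g)(t)\neq0$. Put $f=g*g$. Then
\[
(f*f)(0)=\int f^2\,d\nu>0,\qquad\qquad \int f*f\,d\nu=0 .
\]
So the continuous function $\psi=2(f*f)(0)-2(f*f)$ is not identically zero.

\medskip
\noindent {\it Step 2: compactness.}
Let $G_n$ denote the operator on $L^2(\Gamma_n,\mu)$ with kernel $g(d)$, and put
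$\varphi_n(x)=G_n^2(x,\cdot)$. By Step 1,
\begin{equation}
\label{eq:psi}
\|\varphi_n(x)-\varphi_n(y)\|^2=\psi(d(x,y))+o(1).
\end{equation}
The triangle inequality for three vertices on a geodesic gives
\[
\bigl|\sqrt{\psi(s+t)}-\sqrt{\psi(s)}\bigr|\leq\sqrt{\psi(t)}
\qquad\qquad(s,t\geq0,\ s+t\leq1).
\]
If the zeros of $\psi$ accumulated at $0$, then $\psi$ would vanish on a dense set.
So $\psi>0$ on some interval $(0,r]$.

Let $C=\max|g|$. The vector $\varphi_n(x)$ is the image under $G_n$ of a vector of
norm at most $C$. The Hilbert-Schmidt norm of $G_n$ is at most $C$, so at most
$C^2/\eta^2$ of its eigenvalues exceed $\eta$ in absolute value. It follows that
for each $\eta>0$, the image of $\varphi_n$ is covered by a number of $\eta$-balls
that is bounded independently of $n$.

Now fix $0<s<r$, and consider an $s$-separated subset of a ball of radius $r/2$ in
$\Gamma_n$. By (\ref{eq:psi}), for large $n$ its image is separated by a positive
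constant that depends only on $s$. So its size is bounded. Therefore each ball of
radius $r/2$ is covered by at most $N(s)$ balls of radius $s$, where $N(s)$ does
not depend on $n$.

Suppose a ball of radius $\rho$ in $\Gamma_n$ is covered by $N$ balls of radius
$r/4$. Since $d$ is a scaled path metric and $D_n$ is large, the concentric ball of
radius $\rho+r/8$ is covered by $N$ balls of radius $r/2$. Hence it is covered by
$N\cdot N(r/4)$ balls of radius $r/4$. After $\lceil 8/r\rceil$ such steps we have
covered $\Gamma_n$. So the spaces $\Gamma_n$ are uniformly totally bounded.

\medskip
\noindent {\it Step 3: the limit space.}
We apply Gromov's compactness theorem \cite[Section 7.4]{BBI} and the weak
compactness of probability measures. They give a compact metric space $(S,d)$ with
a probability measure $\mu$, and maps $\Gamma_n\to S$, with the following
properties. The distortions of the maps tend to $0$, their images become dense, and
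the images of the uniform measures tend to $\mu$.

The space $S$ is geodesic and has diameter 1. For all $x,y\in S$, the joint
distribution of $d(x,\cdot)$ and $d(y,\cdot)$ is $\pi_{d(x,y)}$. In particular, the
measure of a ball does not depend on its center, so $\mu$ has full support. Thus
$S$ is distance-regular. By Corollary \ref{cor:wang} it is a rank one space with
its Riemannian distance and normalized volume. So $\Gamma_n$ is $\varepsilon$-close
to $S$ for large $n$, which is a contradiction.
\epf

\begin{remark}\rm
Every rank one space $S$ is needed in Theorem \ref{thm:graphs}. Choose finite
$\eta_n$-dense subsets of $S$ that become equidistributed. Join two points when
their distance is at most $r_n$, where $r_n\to0$ and $\eta_n/r_n\to0$. Then
$r_n\partial$ approaches the Riemannian distance uniformly. So these graphs are
$\delta_n$-distance-regular with $\delta_n\to0$, and they converge to $S$. They are
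not $\varepsilon$-quasirandom for a small fixed $\varepsilon$ and large $n$,
because in $S$ we have $\pi_0\neq\nu\otimes\nu$ and $0$ is in the support of $\nu$.
\end{remark}

\noindent
Theorem \ref{thm:smooth} does not use the polynomial properties. We conjecture that
homogeneity does not depend on them either: every compact association scheme on a
connected space should have a transitive group of automorphisms.

\end{document}
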